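# Nearly Instance-Optimal Out-of-Order Sliding-Window Aggregation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The finger B-tree aggregator FiBA maintains a monoid product over a sliding window in amortized $O(\log\Delta)$ time per change, where $\Delta$ is the out-of-order distance. This is optimal for the worst stream with a given $\Delta$, but an individual stream may be far easier. Matching the best aggregation tree on every stream contains the dynamic optimality problem for binary search trees, whose best competitive ratio has stood at $O(\log\log n)$ since 2004.

This paper presents LoWA, a deterministic online aggregator for arbitrary monoids. On every stream, the number of nodes it touches is within a factor $2^{O((\log^* n)^3)}$ of the best offline search tree. The same bound holds for its comparisons and monoid operations. In particular, LoWA is an online binary search tree whose competitive ratio grows more slowly than every fixed iterate of the logarithm.

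## 1 Introduction

Values in a data stream often arrive out of timestamp order, and a window aggregate must combine them in the right order regardless. Tangwongsan, Hirzel, and Schneider [21] solved this problem with FiBA. It needs only associativity, and it takes amortized $O(\log\Delta)$ time for a change at distance $\Delta$ from the nearer end of the window.

Distance is only one reason why a stream can be easy. Suppose two sorted sources are merged and one lags by half a window. Then FiBA pays $\Theta(\log n)$ per late value, although a tree arranged as two queues pays amortized $O(1)$. Other arrival patterns call for other trees. We ask whether one online aggregator can do nearly as well as the best tree for each stream.

This paper introduces the log-weight aggregator (LoWA), which does so up to a factor $2^{O((\log^* n)^3)}$. Even for a fixed set of timestamps, this improves on the $O(\log\log n)$ ratio of Tango trees [8], the best previous bound towards the dynamic optimality conjecture [18].

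LoWA lays out the timestamps on a line and balances a tree according to lengths on that line. When a timestamp is used, every distance from it is replaced by its logarithm. The analysis compares this layout directly with the optimal tree, which it treats as an electrical network.

The result has two limits. The ratio is not constant, so dynamic optimality remains open. Also, as is usual in the search-tree model, the computation that chooses the rotations is not charged. For LoWA it takes polynomially many operations on real numbers, including logarithms. We make no claim about practical running time.

## 2 Problem Statement: Competitive OoO SWAG

Fix a monoid $(S,\otimes,\mathbf 1)$. The out-of-order sliding-window aggregation (OoO SWAG) data type [21] stores values $v_1,v_2,\dots$ at timestamps $t_1<t_2<\cdots$. It has three operations.

- `insert(t,v)` adds $v$ at time $t$. If $t$ is present, its value is multiplied on the right by $v$.
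- `evict(t)` removes $t$ if it is present.
- `query()` returns $v_1\otimes v_2\otimes\cdots$.

**Cost model.** An *aggregation tree* is a binary search tree whose keys are the timestamps and two sentinels $\pm\infty$. Each node stores the product over its subtree, so `query()` just reads the root.

Every other operation *requires* certain keys. An insert requires $t$ if it is present, and its two neighbors otherwise. An evict requires both neighbors of $t$, and also $t$ if it is present.

To serve an operation, the tree touches a connected set of nodes containing the root and the required keys. It adds or removes $t$ as needed and rearranges the touched nodes arbitrarily. The *cost* is the number of touched nodes. Up to a constant factor, this bounds both the comparisons and the applications of $\otimes$.

Let OPT be the least cost of serving a sequence that is known in advance. When every operation inserts at an existing timestamp, this is the standard binary search tree problem.

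**Theorem 2.1.** *Consider any operation sequence that starts with $n_{\rm init}$ keys and never has more than $n$. LoWA serves it online at cost at most*
$$2^{O((\log^* n)^3)}\,(\mathrm{OPT}+n_{\rm init}).$$

## 3 Log-Weight Aggregator (LoWA)

### 3.1 Basic Algorithm: A Weighted Guide Tree

LoWA partitions an interval of the real line into *cells*. Each key is a boundary between two cells, in timestamp order. The remaining boundaries are dummies. The *weight* of an interval is its length, and $W$ is the total weight.

The *guide tree* is a binary tree whose leaves are the cells. Each node spans an interval, and each internal node corresponds to the boundary between its children. A single or double rotation is *profitable* if it at least halves the product of the weights of the internal nodes.

LoWA maintains three invariants.

- **(I1)** Adjacent cells have weights within a factor 100.
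- **(I2)** Each end cell has weight at least $W/4$.
- **(I3)** No rotation is profitable.

By (I3), an internal node has at most $3/4$ of the weight of its grandparent. Otherwise, lifting an outer grandchild would divide the product by at least 3. Lifting an inner grandchild by a double rotation would divide it by at least $(3/4)^2/(1/4)>2$.

So a key next to a cell of weight $w$ has depth $O(1+\ln(W/w))$. We also get a *packing property*: each point lies in $O(1)$ internal nodes with weight in any given range $[a,2a]$.

### 3.2 Breaking the $O(\log\log n)$ Barrier

When key $x$ is required, a cell whose ends lie at distances $y<y'$ from $x$ gets weight $\ln(y'/y)$. Three facts make this rule work.

**Reweighting lowers a determinant.** The optimal tree can be assumed to have $x$ at its root, so the two sides of $x$ are almost disconnected in it. The logarithm disconnects them in the layout as well. A determinant that compares the layout with the tree can only fall.

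**A second potential covers the remaining case.** If the determinant barely falls, the optimal tree must couple places that are far apart in the layout. Reweighting shrinks such a distance from $u$ to about $\log u$. That can happen only $O(\log^* n)$ times.

**Rebalancing is cheap.** Every weight changes, but on a small, distant subtree the change is almost a Möbius map. These changes cannot unbalance many nodes.

### 3.3 Using Log Weights

For each required key $x$, LoWA performs one *step*. Call the two cells adjacent to $x$ *central*.

1. Give both central cells weight 2. Give every other cell weight $\ln(y'/y)$, as above.
2. Rearrange the internal nodes of weight at least 1 into a perfectly balanced tree, keeping the subtrees below them intact.
3. Pad each end with a new cell whose weight is the total weight after line 1. Attach these cells at the root.
4. While some cell is more than 100 times as heavy as a neighbor, split it in ratio $1:9$, with the small part next to that neighbor.
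5. While some rotation is profitable, perform it.

After its steps, an insertion of a new key halves the cell to the right of its predecessor. The new boundary becomes the key, and lines 4–5 run again. An eviction turns its key into a dummy.

The aggregation tree is the guide tree with the dummies removed and with rotations postponed until they are needed. Appendix A gives the details.

LoWA works in *epochs*. An epoch that starts with $n_0$ keys lasts for $n_0$ operations, not counting `query()`. It begins with a balanced tree on $n_0+1$ equal cells, followed by lines 3–5.

The *span* of a step is $d=2+\ln(W/w)$, where $w$ is the weight of the cell to the right of $x$ before the step. Let $D$ be the total span in an epoch. Let $\mathrm{OPT}_e$ be the cost of a fixed optimal execution during that epoch.

**Theorem 3.1.** *In every epoch, $D\le 2^{O((\log^* n_0)^3)}(\mathrm{OPT}_e+n_0)$.*

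**Theorem 3.2.** *In every epoch, LoWA has cost at most $2^{O(\log^* n_0)}(D+n_0)$.*

The proofs are in Appendices B and C.

*Proof of Theorem 2.1.* Combine the two theorems and sum over epochs. A complete epoch has $n_0\le\mathrm{OPT}_e$. The last epoch has $n_0\le n_{\rm init}+\mathrm{OPT}$. ∎

## 4 Window Sharing

Windows of different sizes can share one tree through range queries [21]. Let `query(t_from,t_to)` require the keys that inserts at its two endpoints would require. Its answer is then a product of touched values and of aggregates stored at children of touched nodes.

Our proofs allow up to four required keys per operation. Theorem 2.1 therefore also holds for sequences that include range queries.

## 5 Related Work

**Out-of-order aggregation.** FiBA [21] and its extension to bulk changes [22] give bounds in terms of distances and bulk sizes. They do not compare against the best tree for each stream.

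**Competitive search trees.** Tango trees [8] are $O(\log\log n)$-competitive. Chmel et al. [5] prove an $\tilde O(\log\log n)$ ratio for splay trees. Like us, they charge directly to the optimal tree. Guo et al. [10] prove a sublogarithmic ratio for Greedy, and Lewenstein [14] improves it to $O(\log\log n)$. Neither of Wilber's lower bounds is tight [13, 4].

Constant ratios are known when rotations are free [2], and when the competitor must stay weight-balanced [12]. Cao, Qi, and Wang [3] achieve the unified bound with an online tree.

**Techniques.** The guide tree follows weight-balanced and biased trees [17, 1]. Its potential is a sum of logarithms, as in [18]. Postponing rotations goes back to Lucas [15]. Sleator, Tarjan, and Thurston [19] brought hyperbolic geometry to the study of rotations.

Our determinant and kernel are finite analogues of the universal Liouville action and the Grunsky kernel of conformal welding [20], although we use no theorem from that theory. Lemma B.1 uses the Koebe principle of one-dimensional dynamics [16]. Lemma C.1 adapts the deterministic coin tossing of Cole and Vishkin [6].

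## 6 Conclusion

One online aggregation tree comes within a factor $2^{O((\log^* n)^3)}$ of the best tree for every stream, for any monoid. It remains open to make the factor constant, and to choose the rotations in time proportional to their number.

## Appendix A: Cells and the Aggregation Tree

Throughout the appendices we fix one epoch. It has at most $4n_0$ steps. The letters $c,C$ denote positive absolute constants that may change from line to line. Let $D'=\sum\ln d$, summed over the steps.

In a step, write $\sigma$ for the new weight of a non-central cell, and put $\beta=\sum\sigma^2$. The invariants imply three facts:

- Every $\sigma$ is at most $\ln 101$.
- The first and last non-central cells on each side have $\sigma\ge c$.
- The total weight after line 1 is $\Theta(d)$.

**Lemma A.1.** *The invariants are maintained. The number of cells created and the sum $\sum\beta$ are both $O(n_0+D')$. Every span is $O(n_0\log n_0)$.*

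*Proof.* Let $\Upsilon\ge0$ be the sum of $\ln\frac{w+w'}{2\sqrt{ww'}}$ over pairs of adjacent cells. Initially $\Upsilon=O(\log n_0)$. A split in line 4 changes it by at most
$$\Big(\ln\tfrac{0.11}{1.01}+\tfrac12\ln10\Big)+\ln\tfrac1{0.6}+\tfrac12\ln\tfrac1{0.9}<-\tfrac13 .$$
Padding adds $O(\ln d)$, and halving a cell adds $O(1)$.

Let $\phi(\sigma)=\ln\frac{\sinh(\sigma/2)}{\sigma/2}$. A cell $[y,y']$ has old weight $\sqrt{yy'}\,\sigma e^{\phi(\sigma)}$. So for consecutive non-central cells, numbered outwards, line 1 lowers their term by
$$\phi(\sigma_i+\sigma_{i+1})-\tfrac12\phi(\sigma_i)-\tfrac12\phi(\sigma_{i+1})+\tfrac14(\sigma_{i+1}-\sigma_i).$$
The last part telescopes to $O(1)$. The function $\phi$ is superadditive, and $\phi(\sigma)\ge c\sigma^2$ in our range. Terms involving a central cell are $O(1)$. Hence line 1 lowers $\Upsilon$ by at least $c\beta-C$. This proves both counts.

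If $M$ is the largest number of cells, then (I1) gives $d\le CM$. So $M\le Cn_0\ln(CM)$, and $M=O(n_0\log n_0)$.

Invariants (I1) and (I3) hold by construction. The pieces of a padding cell have relative weights $0.9,0.09,\dots,10^{-j}$, and only the innermost one can be split further. This gives (I2). ∎

**Lemma A.2.** *If the guide tree rearranges or adds $N$ nodes in total, the aggregation tree can follow it online at cost $O(n_0+D+N)$.*

*Proof.* Choose one representative cell in each gap determined by the keys. The representatives induce a binary tree within the guide tree. We read it as a search tree on the keys and call it the *virtual tree*. No key is deeper there than in the guide tree, and a guide rotation causes at most one virtual rotation.

Any rearrangement of $k$ connected nodes takes $O(k)$ rotations [7]. Inserting or evicting a key adds or removes one representative. This alters $O(1)$ root paths, whose lengths are bounded in terms of the guide depths of the required keys. It can therefore be done by proportionally many rotations and one insertion or deletion of a leaf key.

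A required key has depth $O(d)$ at its step. Its depth then grows by at most the guide work done during the operation. So the virtual rotations and virtual search paths total $O(n_0+D+N)$.

The real tree keeps a list of pending virtual rotations. To serve an operation, let $U$ be the set of keys on the virtual paths to the required keys. Scan the list backwards. Select every rotation that involves a key of $U$, and add both its keys to $U$.

Rotations on disjoint pairs of keys commute, so the selected ones can be moved to the front of the list. Undoing them in reverse order shows that the final set $U$ is connected in the real tree and contains its root. Touch $U$ and perform them.

The remaining rotations avoid the required paths, so they commute with the insertion or deletion of the leaf key. Each rotation is performed only once. ∎

## Appendix B: The Weights Are Competitive

This appendix proves Theorem 3.1. We write $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

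### B.1 The optimal tree as a network

Extend the optimal tree to a binary tree $T$ whose leaves are the cells, by hanging a tree in each gap. We may assume that $x$ is the root of $T$ during the step for $x$. Rotating it up and back multiplies the cost by a constant.

A *spine* is the path of all nodes whose intervals share a given left endpoint, or a given right endpoint. Build a plane multigraph, the *mesh*, from $T$ as follows.

- Join consecutive leaves, and join the last leaf to the first. This cycle is the outer boundary.
- Close each nontrivial spine into a cycle by an edge from its top to its leaf.
- Fill that cycle with a (2,4)-tree whose leaves are the vertices of the spine. Join each level of this tree into a cycle.

All vertex degrees and all inner face sizes are bounded.

A rotation or leaf split inserts or deletes $O(1)$ spine elements. In an initially empty (2,4)-tree, leaf insertions and deletions cause amortized $O(1)$ structural changes [11]. So the mesh undergoes amortized $O(1)$ *local changes*. Each replaces a bounded connected subgraph by another with the same attachments.

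A padding cell is added by splitting the end leaf. To insert a key, first make its predecessor the root and its successor the right child of the root. Then put the new node on top of the tree in the gap. This also changes only $O(1)$ spine elements.

Give every edge unit conductance. For values $a=(a_i)$ on the leaves, let $a^{\mathsf T}\Lambda a$ be the least energy of an extension to the whole mesh.

Each cell $J_i$ carries a probability measure $\nu_i$, which is uniform when the cell is created. Line 1 pushes the measures of non-central cells forward by the logarithm. After line 4 we reset $\nu_i$ to uniform if $J_i$ was central, is new, or has a new neighbor.

**Lemma B.1.** *The density of $\nu_i$ is always at most $C/|J_i|$.*

*Proof.* On each side of $x$, line 1 acts on the distance $y$ by $h(y)=2+\ln(y/w)$, where $w$ is the weight of the central cell. Extend this to $y\le w$ by $4y/(y+w)$.

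This $C^2$ map has nonnegative Schwarzian derivative. Equivalently, $(h')^{-1/2}$ is concave. The property is preserved by composition.

Between resets, $x$ is never interior to the union of $J_i$ and its neighbors. So the composed map has positive concave $(h')^{-1/2}$ on that union. By (I1) at the last reset, this function varies by a bounded factor on $J_i$. End cells are reset at every step. ∎

### B.2 Two potentials

Let $H$ be the real Hilbert space of functions on $\mathbb R$ modulo constants, with
$$\|f\|^2=\frac1{2\pi}\int|\xi|\,|\hat f(\xi)|^2d\xi=\frac1{2\pi}\iint\frac{(f(y)-f(y'))^2}{(y-y')^2}\,dy\,dy' .$$
This is the Dirichlet energy of the harmonic extension of $f$ to the upper half-plane $\mathbb H$. Let $f^\sharp$ be $2\partial_z$ of that extension. Then $f\mapsto f^\sharp$ is an isometry onto the holomorphic functions in $L^2(\mathbb H)$.

Let $\mathcal H$ be the Fourier multiplier $i\operatorname{sgn}\xi$. It satisfies $(\mathcal Hf)^\sharp=if^\sharp$ and $\langle f_1,\mathcal Hf_2\rangle=\int f_1\,df_2$.

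Define a positive operator $X$ of finite rank by
$$\langle f,Xf\rangle=a^{\mathsf T}\Lambda a,\qquad a_i=\int\mathcal Hf\,d\nu_i .$$
Write $\Lambda=\sum_jc^{(j)}c^{(j)\mathsf T}$, where the entries of each $c^{(j)}$ sum to zero. Then $X=\sum_j\varphi_j\otimes\varphi_j$, where $\varphi_j$ is the compactly supported function with $d\varphi_j=\sum_ic_i^{(j)}\nu_i$.

Put $P=X(1+X)^{-1}$. If $P=\sum_j\lambda_ju_j\otimes u_j$ with orthonormal $u_j$, define
$$K_P(z,z')=\sum_j\lambda_j\,u_j^\sharp(z)\,u_j^\sharp(z').$$
This kernel is linear in $P$. As an integral operator, it has norm at most $2\|P\|$ and trace norm at most $\|P\|_1$.

Choose parameters
$$\delta=c_0/r^2,\qquad B=\delta^{-3/2},\qquad L_1=\delta^{-4},\qquad L_{i+1}=e^{\sqrt{L_i}},$$
where $c_0$ is a small constant. By Lemma A.1, some $r=O(\log^*n_0)$ makes $L_{r+1}$ exceed every span. Let
$$g(u)=\sum_{i=1}^r\big(1-e^{-u/L_i}\big).$$
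With dist denoting hyperbolic distance, the two potentials are
$$\Phi=\ln\det(1+X),\qquad \Psi=\iint g(\operatorname{dist}(z,z'))\,|K_P(z,z')|^2\,d^2z\,d^2z' .$$
Both are nonnegative.

For every $L>0$, the kernel $e^{-\operatorname{dist}/L}$ is positive definite on the hyperbolic plane [9]. The same holds on the line. Entrywise multiplication by a positive definite kernel with unit diagonal does not increase operator norms. So for kernels $K,K'$ of bounded operator norm, and for either distance,
$$\Big|\iint g(\operatorname{dist})\,(|K|^2-|K'|^2)\Big|\le Cr\,\|K-K'\|_1. \tag{1}$$

Call a change of $X$ *minor* if it has bounded rank and changes the quadratic form $1+X$ by a bounded factor. A minor change moves $\Phi$ by $O(1)$. By (1), it moves $\Psi$ by $O(r)$.

Local changes of the mesh are minor. So are resets and splits, because two averages of a function $F$ with bounded densities on a common interval differ by $O(\|F\|)$. Padding has bounded rank and factor $O(d)$, so it moves $\Phi$ by $O(\ln d)$ and $\Psi$ by $O(r)$.

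The initial state arises from a single cell, where $X=0$, by $O(n_0)$ splits of bounded ratio and $O(n_0)$ rotations. In total there are $O(\mathrm{OPT}_e+n_0+D')$ minor changes.

### B.3 A consequence of planarity

Call $z\in\mathbb H$ *fine* if the interval of radius $K_0\operatorname{Im}z$ about $\operatorname{Re}z$ is covered by cells of length at most $\operatorname{Im}z/K_0$. Here $K_0$ is a large constant. Let $u_z\in H$ be the unit vector for which $u_z^\sharp$ is the normalized Bergman kernel at $z$.

**Lemma B.2.** *Assume (I1) and (I2). For every fine $z$,*
$$(\operatorname{Im}z)^2\int|K_P(z,z')|^2\,d^2z'+\sum_{u\in\{u_z,\mathcal Hu_z\}}\langle u,(P-P^2)u\rangle\ \ge\ c .$$

*Proof.* **Two area bounds.** For leaf values $a,b$, let $\mathrm{Area}(a,b)=\oint a\,db$ along the closed polygon with vertices $(a_i,b_i)$. Extend $a$ and $b$ harmonically to the mesh. The area is the sum of the areas contributed by the inner faces. These have bounded size, so Cauchy–Schwarz gives
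$$\mathrm{Area}(a,b)^2\le C\,(a^{\mathsf T}\Lambda a)(b^{\mathsf T}\Lambda b). \tag{2}$$

Next, $d(Xf)=\sum_i(\Lambda a)_i\nu_i$. So the values of $Xf$ at cell boundaries are partial sums of the boundary currents. They are the boundary values of the conjugate harmonic function on the dual graph, which has the same energy.

The curve $(Xf_1,Xf_2)$ is the polygon through these values. Its area is a sum over the vertices of the mesh, which have bounded degree. Hence
$$\langle Xf_1,\mathcal HXf_2\rangle^2\le C\,\langle f_1,Xf_1\rangle\langle f_2,Xf_2\rangle. \tag{3}$$

**Interpolation.** For $F\in H$, put $\bar F_i=\int F\,d\nu_i$. Let $IF$ be the continuous function that is linear on each cell, equals $\bar F_i$ at the left end of $J_i$, and equals $\bar F_1$ outside the cells. Then $\int IF_1\,d(IF_2)=\mathrm{Area}(\bar F_1,\bar F_2)$.

We claim that $\|IF\|\le C\|F\|$. Add an extra cell of length $W$ at each end. Let $J^*$ be the union of $J$ and the next cell. For the last original cell and the two extra cells, let $J^*$ instead be the union of all cells. Let $\mathcal E(J^*)$ be the double integral for $\|F\|^2$ restricted to $J^*\times J^*$. These quantities sum to $O(\|F\|^2)$.

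By Lemma B.1 and the invariants, the squared increment of $IF$ on $J$ is $O(\mathcal E(J^*))$. So is the mean square of $F-IF$ on $J$. Now consider the pairs in the double integral.

- Pairs in equal or adjacent cells are controlled by the increments and by $\mathcal E$.
- In any other pair of cells, the points are separated by a constant fraction of the length of either cell. Their contribution to $\|F-IF\|^2$ is controlled by the mean squares.
- Pairs with a point beyond the extra cells contribute $O(W^{-1}\int|IF-\bar F_1|^2)=O(\|F\|^2)$ to $\|IF\|^2$.

This proves the claim. For a fixed smooth $F$ of compact support, the same estimates give $\|F-IF\|\to0$ as the cells around its support shrink. Such functions are dense in $H$. So for any $\epsilon>0$, a large enough $K_0$ ensures that $I$ moves $u_z$ and $\mathcal Hu_z$ by at most $\epsilon$.

**Conclusion.** Suppose the left side of the lemma is at most $\epsilon^2$. The complex-antilinear part of $P$ has kernel $K_P/2$, so $\|[P,\mathcal H]u_z\|=O(\epsilon)$.

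Let $u\in\{u_z,\mathcal Hu_z\}$ and $f=(1-P)u$. Then $Xf=Pu$ and $\langle f,Xf\rangle\le\epsilon^2$. By (3), $\|P\mathcal HPu\|=O(\epsilon)$. Also
$$P\mathcal HPu=P^2\mathcal Hu+O(\epsilon)=P\mathcal Hu+O(\epsilon).$$
So $\|Pu\|=O(\epsilon)$ for both choices of $u$.

The two functions $\mathcal Hf$ are therefore within $O(\epsilon)$ of $\mathcal Hu_z$ and $-u_z$. By interpolation, their averages enclose area $-1+O(\epsilon)$. By (2), that area is $O(\epsilon^2)$. This is a contradiction for a small constant $\epsilon$. ∎

### B.4 One reweighting

Just before line 1, make two changes. Replace the mesh by the disjoint meshes of the two subtrees of $x$. Give each central cell, of weight $w$, the measure $dy/y$ on distances $w/e\le y\le w$. These changes are minor, because the two central averages differ by $O(\|f\|)$.

Now choose each $\varphi_j$ on one side of $x$, and transport all measures by the logarithm. Afterwards, rejoin the mesh, which is again minor. The next lemma concerns the transport.

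**Lemma B.3.** *There is a $\gamma\ge0$ such that the transport lowers $\Phi$ by at least $\gamma$ and lowers $\Psi$ by at least $cd-C\beta-r\cdot\mathrm{Err}$. Here $\mathrm{Err}$ denotes any quantity bounded by*
$$C\sqrt\delta\,d+e^{CB}\gamma+C\ln d .$$

*Proof.* Put $x=0$ and use the coordinate $s=\ln|y|$ on each side. A function becomes a pair $(f_R,f_L)$ in $H_0=H\oplus H$. Each $\varphi_j$ lies in the subspace $H_S$ of pairs supported where the measures lie, that is, in two intervals of length $O(d)$.

**Part 1: estimates on $H_S$.** We use three consequences of the bounded support.

**(E1)** *An orthonormal basis $(e_k)$ of $H_S$ satisfies $\sum_k|\xi||\hat e_k(\xi)|^2\le Cd$ for every $\xi$.*

To see this, let $\chi$ be a smooth cutoff at scale $d$ that equals 1 on the support. Test $f$ against $\chi e^{-i\xi s}$ minus its translate by $Cd$, which misses the support. The squared dual norm of this test function is at most
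$$C\int d^2(1+d|\eta+\xi|)^{-4}\min(d,1/|\eta|)\,d\eta\le Cd/|\xi|.$$

**(E2)** *A multiplier with $|m(\xi)|\le|\xi|^{-3/2}$ has $j$th singular value $O((d/j)^{3/2})$ on $H_S$, for $j\ge3$. In particular, $e^{-|\xi|}$ has trace norm $O(d)$ there.*

Indeed, require $f$ to have mean zero on each of $j$ equal subintervals of length $\ell$. The double integral gives $\|f\|_{L^2}^2\le C\ell\|f\|^2$. So the primitive of $f$ has squared $L^2$ norm at most $C\ell^3\|f\|^2$, and this bounds $\|mf\|^2$.

**(E3)** *For $f$ supported in a given interval, restrict $f^\sharp$ to a region covered by $k$ discs whose doubles miss the interval. This restriction has trace norm $O(k)$. A disc about $\infty$ is allowed.*

This holds because $f^\sharp$ extends by reflection across the rest of the real line. Restricting a holomorphic $L^2$ function to a disc of half the radius has geometrically decaying singular values.

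**Part 2: the determinant.** The logarithm maps $\mathbb H$ to a strip of width $\pi$. Let $q=e^{-\pi|\xi|}$, and let $J$ swap the two components of $H_0$. Solving the Dirichlet problem in the strip shows that the old squared norm is $\langle f,Ef\rangle$, where
$$E=\coth\pi|\xi|-\frac{J}{\sinh\pi|\xi|}=\frac{1-qJ}{1+qJ},\qquad E^{1/2}=\frac{1-qJ}{\sqrt{1-q^2}} .$$
We identify the old space with $H_0$ through $E^{1/2}$. From now on, $P$ is the operator built from the $\varphi_j$ in $H_0$. The operator $P_{\rm old}$ is built from the $E^{1/2}\varphi_j$.

Suppose there are $k$ functions $\varphi_j$. Let $V\subset H_0\oplus\mathbb R^k$ be the span of the vectors $(\varphi_j,\mathbf e_j)$, and let $\Pi$ be the projection onto $V$. The $H_0$ block of $\Pi$ is $P$. Put $\hat E=E\oplus1$. The $H_0$ block of the projection $\Pi_+$ onto $\hat E^{1/2}V$ is $P_{\rm old}$.

For $|t|\le1$, let $U_t$ be the compression of the form $\hat E^t$ to $V$. Negating everything that belongs to the left side preserves $V$ and turns $\hat E$ into $\hat E^{-1}$. So $\det U_t=\det U_{-t}$. For $f\in V$,
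$$\|\hat E^{t/2}f-\hat E^{-t/2}U_{-t}^{-1}f\|^2=\langle f,(U_t-U_{-t}^{-1})f\rangle. \tag{4}$$
Hence $U_t\succeq U_{-t}^{-1}$, and $\det U_t\ge1$. Define $\gamma=\ln\det U_1$.

The old value of $\Phi$ exceeds its value in $H_0$ by exactly $\gamma$. On the new line, inner products within one side are those of $H_0$. The determinant of a positive definite block matrix is at most the product of the determinants of its diagonal blocks. So the new value of $\Phi$ is at most its value in $H_0$. This proves the first claim.

**Part 3: what $\gamma$ controls.** Let $Y=\hat E(1+\hat E)^{-1}$. Write $U_{-1}^{1/2}U_1U_{-1}^{1/2}=1+A$. Then $A\succeq0$ and $\ln\det(1+A)=2\gamma$.

Take $t=1$ in (4), and apply the contraction $\hat E^{1/2}(1+\hat E)^{-1}$ to the vector on the left. With $f'=(1+U_{-1}^{-1})f$, the result is $Yf'-U_{-1}^{-1}f$. Therefore
$$\|(1-\Pi)Yf'\|\le\big\|A^{1/2}(U_{-1}^{1/2}+U_{-1}^{-1/2})^{-1}f'\big\| .$$
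The $j$th squared singular value of $(1-\Pi)Y\Pi$ is thus at most $\min(1,\lambda_j(A))$. Summing gives $\|[Y,\Pi]\|_2^2\le C\gamma$.

We have $2Y-1=(-qJ)\oplus0$. The off-diagonal block $\Pi_{12}$ of $\Pi$ satisfies $\Pi_{12}\Pi_{12}^*=P-P^2$. Reading off the blocks of the commutator gives
$$\|[q^2,P]\|_2^2+\operatorname{tr}\big(q^2(P-P^2)\big)\le C\gamma. \tag{5}$$

The principal angles $\omega_j$ between $V$ and $\hat E^{1/2}V$ satisfy
$$\prod_j\cos^2\omega_j=(\det U_{1/2})^2/\det U_1\ge e^{-\gamma}.$$
So $\sum\sin^2\omega_j\le\gamma$. Since $(1-\Pi_+)\Pi=(1-\Pi_+)(1-\hat E^{1/2})\Pi$, estimate (E2) gives $\sin\omega_j\le C(d/j)^{3/2}$. Use the first bound for $j\le d/\delta^2$ and the second for the other $j$. This yields
$$\|P_{\rm old}-P\|_1\le2\sqrt{\gamma d}/\delta+C\delta d\le\mathrm{Err}. \tag{6}$$

**Part 4: one kernel in two geometries.** Write points as $s+i\theta$. Let $\Omega_1$ be the strip $0<\theta<\pi$. Let $\Omega_0$ be the disjoint union of the half-planes $\theta>0$ and $\theta<\pi$, which carry $f_R$ and $f_L$. Let $\operatorname{dist}_1$ and $\operatorname{dist}_0$ be their hyperbolic distances.

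For $a\in\{0,1\}$, let $v_a(\xi,\cdot)$ be the function $e^{-\xi\theta}$ normalized in $L^2(d\theta)$. For $a=1$ it lives on $(0,\pi)$. For $a=0$ it lives on the first half-plane if $\xi>0$, and on the second if $\xi<0$. The map
$$\mathcal U_ab(s+i\theta)=(2\pi)^{-1/2}\int b(\xi)\,e^{i\xi s}\,v_a(\xi,\theta)\,d\xi$$
is unitary from $L^2(\mathbb R)$ onto the holomorphic functions in $L^2(\Omega_a)$.

Define $\mathsf bf=\mathcal U_0^{-1}f^\sharp$. In the strip, the corresponding derivative of the extension of $f$ is $\mathcal U_1\mathsf bE^{1/2}f$. For $\xi>0$, this holds because the coefficient of $e^{-\xi\theta}$ in that extension is $(\hat f_R-q\hat f_L)/(1-q^2)$, while the norm of $e^{-\xi\theta}$ shrinks by $\sqrt{1-q^2}$. The case $\xi<0$ is symmetric.

Put
$$p(\xi,\xi')=\sum_j\lambda_j\,\mathsf bu_j(\xi)\,\mathsf bu_j(\xi').$$
Let $\mu_a$ be the measure on $\Omega_a\times\Omega_a$ with density $|(\mathcal U_a\otimes\mathcal U_a)p|^2$. The kernel $p$ vanishes unless $\xi\xi'>0$. By (E1) and (5),
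$$\int|p(\xi,\xi')|^2d\xi'\le Cd,\qquad \iint_{|\xi|\le B,\ |\xi-\xi'|\ge\delta^5}|p|^2\le e^{CB}\gamma. \tag{7}$$
The second bound holds because $|q(\xi)^2-q(\xi')^2|\ge c\delta^5e^{-2\pi B}$ on that part of the support of $p$.

By (1) and (6),
$$\Psi_{\rm old}\ge\int g(\operatorname{dist}_1)\,d\mu_1-r\,\mathrm{Err}. \tag{8}$$

On the new line, the supports lie in $[1,Cd]$ and $[-Cd,-1]$. Let $\iota$ send $f\in H_S$ to its derivative $f^\sharp$ there. By (E3), $\iota$ is within trace norm $O(\ln d)$ of the map that keeps $f_R^\sharp$ on the right quadrant and $f_L^\sharp$ on the left quadrant. Likewise $\|\iota^*\iota-1\|_1=O(\ln d)$.

The principal-angle argument, with $\iota^*\iota$ in place of $E$, shows that $P$ changes by $O(\ln d)$ in trace norm. The isometric factor of $\iota$ is also that close to $\iota$. So (1) gives
$$\Psi_{\rm new}\le\int g(\operatorname{dist}_0)\,d\mu_0+r\,\mathrm{Err}. \tag{9}$$

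**Part 5: comparing the measures.** For a pair of points, put $u=|s-s'|$. Let $\mathcal C$ be the set of pairs that lie in the same *collar*, either $0<\theta<\delta$ or $\pi-\delta<\theta<\pi$. We view $\mathcal C$ as part of both geometries.

On a collar, $v_1-v_0$ has $L^2(d\theta)$ norm at most $C\sqrt\delta\,e^{-|\xi|}$. By (E2), the two kernels restricted to $\mathcal C$ differ by $C\sqrt\delta\,d$ in trace norm. By (1), replacing $\mu_1$ with $\mu_0$ changes the integrals of $g(u)$ and $g(\operatorname{dist}_0)$ over $\mathcal C$ by at most $r\,\mathrm{Err}$.

We next compare the integrals of $g(u)$ over all pairs. The operator $N_\eta^a=\mathcal U_a^*e^{i\eta s}\mathcal U_a$ is a frequency shift composed with the multiplier
$$\kappa_a(\xi)=\langle v_a(\xi,\cdot),v_a(\xi+\eta,\cdot)\rangle.$$

Since $\|\partial_\xi v_a\|\le1/|\xi|$, we have $|1-\kappa_a|\le C\min(1,\eta^2/\xi^2)$. Identify each half of the strip with part of the corresponding half-plane. Then $\|v_1-v_0\|\le Ce^{-|\xi|}$, so $|\kappa_1-\kappa_0|\le C(e^{-|\xi|}+e^{-|\xi+\eta|})$. Together these give
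$$\int|\kappa_1-\kappa_0|\,d\xi\le C\min(|\eta|,1).$$

Factor this multiplier into two square roots and apply (E1) to each. On the complexification of $H_S$, we get
$$\|\mathsf b^*(N_\eta^1-N_\eta^0)\mathsf b\|_1\le Cd\min(|\eta|,1).$$
Now $\int e^{i\eta(s-s')}d\mu_a=\langle(N_\eta^a\otimes N_{-\eta}^a)p,p\rangle$ and $p=\mathsf bP\mathsf b^{\mathsf T}$. So these integrals for $a=0,1$ differ by $O(d\min(|\eta|,1))$.

Average over a Cauchy variable $\eta$ of scale $1/L_i$. The integrals of $e^{-u/L_i}$ then differ by $O(dL_i^{-1/2})$. The total masses are equal, so the integrals of $g(u)$ differ by $O(\delta^2d)$.

Finally, $\operatorname{dist}_1\ge u$ everywhere. Also $\operatorname{dist}_1\ge\operatorname{dist}_0$ on $\mathcal C$, since each half-plane contains the strip. Hence
$$\int g(\operatorname{dist}_1)\,d\mu_1\ge\int_{\mathcal C}\big(g(\operatorname{dist}_0)-g(u)\big)\,d\mu_1+\int g(u)\,d\mu_1 .$$
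Replace $\mu_1$ by $\mu_0$ on the right, and combine with (8) and (9):
$$\Psi_{\rm old}-\Psi_{\rm new}\ge\int_{\mathcal C^c}\big(g(u)-g(\operatorname{dist}_0)\big)\,d\mu_0-r\,\mathrm{Err}. \tag{10}$$

**Part 6: distances shrink.** Let $\ell,\ell'$ be the heights of the two points above the boundary of their half-plane. By Plancherel's theorem, frequency $\xi$ contributes an exponentially distributed height of rate $2|\xi|$. So (7) gives $\mu_0(\mathcal C^c)\le Cd/\delta$.

We discard three sets of pairs from $\mathcal C^c$, each of mass at most Err.

- Pairs with a height above $1/\delta$ have mass $O(\delta d)$.
- Pairs with $u>Cd$ have mass $O(1)$, by (E3).
- Pairs with $\ell\ge\delta$ and $\ell'<\delta^4$, or the reverse, have mass at most $2\iint|p|^2e^{-2\delta|\xi|}\min(1,2\delta^4|\xi'|)$. The range $|\xi|>B$ gives $O(de^{-2\delta B}/\delta)$. The range $|\xi'|\le B+1$ gives $O(\delta^3Bd)$. The rest is covered by (7).

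The remaining pairs satisfy $\operatorname{dist}_0\le2\ln(1+u)+C\ln(1/\delta)$. If $u\le L_{i+1}^2$, the $i$th term of $g(\operatorname{dist}_0)$ is $O(L_i^{-1/2})$. Otherwise $i<r$, and the $(i+1)$st term of $g(u)$ is at least $1-e^{-L_{i+1}}$. Thus
$$g(u)-g(\operatorname{dist}_0)\ge1-e^{-u/L_1}-C\delta^2,$$
and (10) becomes
$$\Psi_{\rm old}-\Psi_{\rm new}\ge\int_{\ell\ge1}\big(1-e^{-u/L_1}\big)\,d\mu_0-r\,\mathrm{Err}. \tag{11}$$

**Part 7: many pairs are far apart.** Split $p$ according to whether $|\xi-\xi'|\ge\delta^5$. By (7), the part where this holds has mass at most Err on $\{\ell\ge1\}$.

For the other part, fix the heights and $s+s'$. The kernel is then a function of $s-s'$ with bandwidth $O(\delta^5)$. Its squared modulus is everywhere at most $C\delta^5$ times its squared $L^2$ norm. Hence
$$\int_{\ell\ge1}e^{-u/L_1}\,d\mu_0\le C\delta^5L_1d+\mathrm{Err}\le\mathrm{Err}. \tag{12}$$

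It remains to bound $\mu_0(\ell\ge1)=\iint e^{-2|\xi|}|p|^2$ from below. Consider the old points $z=e^{s+i\theta}$ with $1\le\theta\le\pi/2$ and $\ln w\le s\le\ln W$.

The central cells and the two ends spoil fineness for a set of $s$ of length $O(1)$. Any other cell does so only if its $\sigma$ is at least a constant, and then again for length $O(1)$. So the fine points among these have hyperbolic area at least $cd-C\beta-C$.

Integrate Lemma B.2 over these points. The lemma concerns the uncut mesh, whose operator is within trace norm Err of $P$ by (6). Since $\int_1^{\pi/2}v_1^2\,d\theta\le Ce^{-2|\xi|}$, we obtain
$$cd-C\beta\le C\iint e^{-2|\xi|}|p|^2+C\operatorname{tr}\big(e^{-2|\xi|}(P-P^2)\big)+\mathrm{Err}.$$
The trace is at most Err: use (5) for $|\xi|\le B$ and (E1) for $|\xi|>B$. So $\mu_0(\ell\ge1)\ge cd-C\beta-\mathrm{Err}$. With (11) and (12), this proves the lemma. ∎

### B.5 Summing over the epoch

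*Proof of Theorem 3.1.* Let $N=\mathrm{OPT}_e+n_0+D'$. Both potentials start at zero and stay nonnegative. From $\Phi$ we get $\sum\gamma\le CN$. From $\Psi$ and Lemma A.1 we get
$$cD\le Cr\sqrt\delta\,D+e^{CB}N .$$
For small $c_0$, the first term on the right is at most $cD/2$. So $D\le FN$, where $F=e^{O(B)}=2^{O(r^3)}$.

Finally, $F\ln d\le d/2+F\ln(2F)$, and there are at most $4n_0$ steps. This absorbs the term $FD'$ and gives $D\le CF\ln(2F)\,(\mathrm{OPT}_e+n_0)$. ∎

## Appendix C: Tree Rebalancing Cost

This appendix proves Theorem 3.2. A node loses balance when the reweightings tilt its interval. We measure tilt as the turning angle of particles in the hyperbolic plane, and we bound the total turning. All areas in this appendix are hyperbolic.

### C.1 Choosing a common time

Two increasing sequences $a,b$ of equal length are *interlaced* if $a_i\le b_{i+2}$ and $b_i\le a_{i+2}$ wherever these terms are defined.

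**Lemma C.1.** *For every $N$ there are $k,\chi\le2^{O(\log^*N)}$ with the following property. Every integer sequence $0\le a_1<\dots<a_k\le N$ can be given one of $\chi$ colors and an integer mark in $[a_1,a_k]$, so that interlaced sequences of the same color have the same mark.*

*Proof.* For $N\le2$, take $k=4$, so that there are no sequences. Otherwise, let $k',\chi'$ work for $\lfloor\log_2N\rfloor$, and put $k=4k'+5$. The *top* of an interval of positive integers is its unique element of largest 2-adic valuation.

Suppose that for some $i$, the top of $(a_{i-2},a_{i+3}]$ lies in $(a_i,a_{i+1}]$. Use $i$ as the color and that top as the mark. For two interlaced sequences of this color, each mark lies in the larger interval of the other sequence. So the marks are equal.

Otherwise, consider the largest valuations in the $2k'+2$ intervals $(a_{2j-1},a_{2j+1}]$. Adjacent values are distinct. No value exceeds both its neighbors, since that would give the first case. So either the first half of these values is decreasing or the second half is increasing.

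By symmetry, assume the latter, and call the values of that half $\ell_0<\dots<\ell_{k'}$. Recursively color $(\ell_1,\dots,\ell_{k'})$, and let $\ell^*$ be its mark. The color of $a$ is this color together with the choice of half. The mark of $a$ is the first integer in that half with valuation at least $\ell^*$.

Let $b$ be interlaced with $a$ and have the same color. Each interval for $a$ lies within three consecutive intervals for $b$. So $\ell_j(a)\le\ell_{j+1}(b)$ for $1\le j<k'$, and conversely. By induction, the two values of $\ell^*$ agree.

The stretch between the starting points of the two halves lies in the first interval of one of them. There, all valuations are below $\ell^*$. So the marks agree.

The number of colors is at most $k+2\chi'$. ∎

### C.2 Particles

Normalize a step so that $x=0$ and $w=1$. Extend the reweighting of the non-central cells to a diffeomorphism $h$ of $\mathbb R$. By (I1) and (I2), we can choose it with these properties:

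- On the central cells, $h'=\Theta(1)$, and each is mapped to its new position.
- Outside the cells, $h'=\Theta(1/W)$, and $h(y)=y/W$ for $|y|\ge CWd$.
- The first two derivatives of $\ln h'$ are $O((1+|y|)^{-1})$ and $O((1+|y|)^{-2})$.

For $z\in\mathbb H$ with $|z|\le2CWd$, let $m_z$ be the Möbius map that agrees with $h$ to second order at $\operatorname{Re}z$. For other $z$, let $m_z(y)=y/W$. Define
$$M(z)=m_z(z),\qquad e(z)=\Big(\frac{\operatorname{Im}z}{1+|z|}\Big)^2\min\Big(1,\frac{Wd}{|z|}\Big).$$
The function $e$ has integral $O(\ln(Wd))=O(d)$, and it tends to zero outside compact sets. Where $e$ is small, the following facts hold.

**(T1)** The isometry $m_z$ turns the vertical direction at $z$ by $O(\sqrt{e(z)})$. This follows from the bound on $(\ln h')'$.

**(T2)** Rescale so that $z=i$. If $\rho\ge1$, $\operatorname{dist}(z,z')\le\rho$, and $e(z)\le e^{-C\rho}$, then $m_z^{-1}m_{z'}$ is within $e^{C\rho}e(z)\operatorname{dist}(z,z')$ of the identity. If $|z|=O(W)$ before rescaling, then $m_z^{-1}h$ is within $O(e(z))$ of the identity in $C^1$ on bounded intervals.

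Both statements hold because the osculating Möbius map changes at a rate given by the Schwarzian derivative of $h$, which is $O((1+|y|)^{-2})$.

**(T3)** On $\{e\le\varepsilon\}$, the map $M$ is injective and has Jacobian $1+O(e)$. Its image misses area at most $d\varepsilon^{-C}$.

The Jacobian bound follows from (T2). In the osculating range,
$$M(z)=h(\operatorname{Re}z)+ih'(\operatorname{Re}z)\operatorname{Im}z\,\big(1+O(\sqrt e)\big).$$
So two points with the same image are at bounded distance, and (T2) then makes them equal. The curve $\{e=\varepsilon\}$ maps into the box $|\operatorname{Re}z|\le Cd/\varepsilon$, $c\sqrt\varepsilon\le\operatorname{Im}z\le Cd/\varepsilon$. Since $M$ is proper and open, it covers the connected complement of this box.

**The particle system.** At the start of the epoch, every point of $\mathbb H$ is a *particle* carrying a unit tangent vector. In a step, a particle at $z$ adds $e(z)$ to its accumulated error. If the error now exceeds $\varepsilon$, the particle dies. Otherwise it moves by $m_z$, together with its vector. New particles are born at all unoccupied points.

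Measure sets of particles by their area at birth. By (T3), the living particles always have density within a factor 2 of area. Call births after the start, and deaths, *breaks*. Their total measure satisfies
$$Z\le\varepsilon^{-C}D. \tag{13}$$

Let $\alpha_z(t)\in\mathbb R$ be the angle from the vector of particle $z$ to the vertical after $t$ steps, lifted so that its increments are small. It records the position of the boundary point $\infty$ as seen from $z$.

Fix a small constant $\tau$. Take $k,\chi$ from Lemma C.1 with $N=4n_0$. Set
$$e^R=C_1k\chi/\tau^2,\qquad\varepsilon=e^{-C_2R},$$
for large constants $C_1,C_2$.

Suppose two particles are within distance $R+O(1)$ at some time. By (T2), their relative position changes by at most $e^{CR}\varepsilon$ while both live. So throughout that period,
$$\alpha_{z'}(t)=\Gamma(\alpha_z(t))+O(e^{CR}\varepsilon). \tag{14}$$
Here $\Gamma$ is a fixed lift of a Möbius map of the circle. It is increasing, it is $O(e^R)$-Lipschitz, and it commutes with adding $2\pi$. For large $C_2$, both the error in (14) and the increments in (T1) are much smaller than $e^{-2R}$.

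A particle *ticks* when its angle differs by at least $\tau$ from the angle at its previous tick, or at its birth.

**Lemma C.2.** *The total measure of ticks is $O(kZ)$.*

*Proof.* All measures counted below are finite. Indeed, a particle that turns by $\tau$ must visit a fixed compact set at some step.

**Reversals.** A time $t$ is a *valley* of a particle if it is the first minimizer of $\alpha$ on an interval $[t_1,t_2]$ of its life such that

- $\alpha(t_2)\ge\alpha(t)+\tau$, and
- either $\alpha(t_1)\ge\alpha(t)+\tau$ or $t_1=0$.

The smallest such interval is the *window* of the valley. It has no other valley in its interior, so each time lies in $O(1)$ windows of a given particle. *Peaks* are defined symmetrically. Let $N_v$ be the total measure of valleys.

Consider a valley $t$ of $z$. Its *witnesses* are the particles that, at time $t$, lie at distance between $R$ and $R+1$ from $z$, in the middle third of the directions $[\alpha_z(t),\alpha_z(t)+\tau]$. They have measure at least $c\tau e^R$.

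Call the valley *spoiled* if at least half its witnesses have a break in its window. Each break affects valleys of total measure $O(e^R)$. So the spoiled valleys have measure $O(Z/\tau)$.

Let $z'$ be a witness without such a break. It sees that arc of directions as the whole circle except for an arc of length $O(e^{-R}/\tau)$, which contains the direction to $z$. By (14), the first minimizer $t'$ of $\alpha_{z'}$ in the window is a valley of $z'$. At time $t'$, the direction from $z'$ to $z$ is within $O(e^{-R}/\tau)$ of vertical.

Given $(z',t')$, this confines $z$ to area $O(1/\tau)$, with $O(1)$ choices of $t$. Counting pairs in both ways gives
$$(N_v-CZ/\tau)\,c\tau e^R\le CN_v/\tau .$$
So $N_v=O(Z)$. The same holds for peaks.

**Runs.** Cut each life at its valleys and peaks into *runs*. A run cannot contain both a rise by $\tau$ and a fall by $\tau$, since it would then contain a further valley or peak.

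We need only the runs whose range is at least $\tau$, and $O(1)$ extra ticks at each cut. Each such run has a break, valley, or peak at one end. So these runs have total measure $O(Z)$.

In each run, list the times at which the angle first completes each full turn. Group them into *blocks* of $k$ consecutive times, and give each block its color and mark from Lemma C.1. Let $N_b$ be the total measure of blocks. The ticks have measure $O(k(N_b+Z))$, so it suffices to show that $N_b=O(Z)$.

**Blocks.** Consider a block $a_1<\dots<a_k$ of $z$. Its witnesses are the particles $z'$ that, at the marked time, satisfy
$$|\operatorname{Re}z'-\operatorname{Re}z|\le\operatorname{Im}z,\qquad e^{-R}\le\operatorname{Im}z'/\operatorname{Im}z\le2e^{-R}.$$
They have measure at least $ce^R$ and lie within distance $R+O(1)$ of $z$.

Call the block spoiled if at least half its witnesses have a break, valley, or peak in $[a_1,a_k]$. As before, the spoiled blocks have measure $O(Z)$.

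Let $z'$ be a witness with no such event, and assume by symmetry that the run is rising. By (14), there is a real $o$ such that $\alpha_{z'}(a_i)=2\pi(o+i)$ for all $i$, up to a small error. Label the pair by the run of $z'$, the integer $\lfloor o\rfloor$, and the color of the block.

Blocks with the same label are interlaced, because $\alpha_{z'}$ never falls by $\tau$ in that run. So they have the same mark. At the marked time, $z$ is confined to area $O(1)$ by the position of $z'$.

A run with $j$ blocks has $O(k\chi(j+1))$ labels. Counting pairs in both ways gives
$$(N_b-CZ)\,ce^R\le Ck\chi\,(N_b+Z).$$
By the choice of $R$, it follows that $N_b=O(Z)$. ∎

### C.3 Counting rotations

*Proof of Theorem 3.2.* For an internal node of weight $w_v$ with child weights $w_L,w_R$, let $b_v=\ln(w_v^2/(w_Lw_R))$. The potential is
$$\Xi=\sum_vb_v=\sum_{v\text{ internal}}\ln w_v+\ln W-\sum_{\text{cells }J}\ln|J| .$$
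It is nonnegative and initially $O(n_0)$. A profitable rotation lowers it by at least $\ln2$. Each new cell raises it by $O(1)$.

**Heavy nodes.** Consider a node rearranged in line 2. Its old weight is at least a constant times the distance from $x$ to its far end. By the packing property, there are $O(d)$ such nodes.

Let a *piece* be a child of such a node that is not itself rearranged. The new weight of a piece is at least a constant times its old weight divided by its parent's old weight. So the sum of $-\ln(\text{new weight})$ over the pieces is at most $O(d)$ plus the old sum of $b_v$ over the heavy nodes.

The rebuilt tree has $O(d)$ pieces and total weight $O(d)$. Apply Jensen's inequality on each of its levels. This shows that the sum of $\ln w_v$ over its nodes is $O(d)$. Hence the heavy nodes raise $\Xi$ by $O(d)$ in the step.

**Light nodes.** For every other node, one step changes $b_v$ by at most 2. Divide the life of each node into *stints*. At the start of a stint, let $I$ be the interval of the node. Its *guards* are the particles within distance 1 of the point $\operatorname{mid}(I)+i|I|$. The stint ends when the node is rearranged, or when every guard has ticked or died.

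Suppose some guard has done neither. In coordinates that keep this guard at $i$, fact (T2) shows that the composed reweighting is within $O(\varepsilon)$ of a rotation about $i$. The angle of that rotation is at most $2\tau$. So the derivative of the composed map varies on $I$ by a factor $1+O(\tau)$. Therefore $b_v$ has changed by $O(\tau)$, and the node is still near the guard.

It follows that a stint raises $\Xi$ by $O(\tau)$, plus at most 2 if it ends through its guards. Charge a stint of the latter kind to the first tick or death of each guard. By packing, each such event is charged by $O(1)$ nodes. By Lemma C.2, there are $O(kZ)$ stints of this kind.

Let $N_{\rm rot}$ be the number of profitable rotations. The other stints number $O(n_0+D+N_{\rm rot})$. Thus
$$N_{\rm rot}\ln2\le C(n_0+D+kZ)+C\tau N_{\rm rot}.$$
The constant multiplying $\tau$ does not depend on $\tau$, so a small $\tau$ absorbs the last term.

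By (13), $kZ\le2^{O(\log^*n_0)}D$. Lemmas A.1 and A.2 now give the theorem. ∎
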